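\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Sharp uniform $L^p$--$L^q$ estimates for oscillatory integral operators with polynomial phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

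\begin{document}
\maketitle

\begin{abstract}
Kang and Kim recently determined the $L^2$ norm of the cutoff-free oscillatory integral operator on the line when the phase is a quasi-homogeneous polynomial. We determine the $L^p\to L^q$ norm for every real polynomial phase and all $1\le p,q\le\infty$, on the plane or on any open semialgebraic set. The norm is comparable to the lower bound given by Knapp examples: a single box if $p\le q$, and a family of boxes with disjoint projections if $q<p$. The constants depend only on $p$, $q$, the degree of the phase and the complexity of the domain.

As consequences, we obtain the global $L^2$ classification for all polynomial phases, and we remove the logarithmic loss from the uniform bilinear estimates of Phong, Stein and Sturm.
\end{abstract}

\noindent\textbf{Keywords } Oscillatory integral operators $\cdot$ uniform estimates $\cdot$ Knapp examples

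\smallskip
\noindent\textbf{Mathematics Subject Classification } 42B20 $\cdot$ 47G10

\section{Introduction}

We consider the operator
\[
T_{P,E}f(x)=\int \ee^{\ii P(x,y)}\mathbf 1_E(x,y)f(y)\,dy,
\]
where $P\in\R[x,y]$ and $E\subset\R^2$ is a nonempty open semialgebraic set. When $E=\R^2$ we write $T_P$. The norm $\|T\|_{p\to q}\in[0,\infty]$ is the supremum of $|\int g\,Tf|$ over bounded, compactly supported $f,g$ with $\|f\|_p=\|g\|_{q'}=1$. We compute this norm up to a factor that is independent of the coefficients of $P$.

Our starting point is the following global counterpart of the local theorem of Phong and Stein \cite{PS97}.

\begin{theorem}[Kang--Kim \cite{KK}]\label{thm:KK}
Let $P$ be quasi-homogeneous with $P_{xy}\not\equiv0$, and let $E$ be the plane or a quadrant. Either $T_{\lambda P,E}$ is unbounded on $L^2$ for all $\lambda>0$, or its norm is comparable to a power of $\lambda$ on each of the ranges $\lambda\ge1$ and $0<\lambda<1$, with constants depending on $P$.
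\end{theorem}

In \cite{KK} the alternative and the two exponents are read off from finitely many Newton polygons. An extension to general polynomials, again on $L^2$, is announced in \cite[Section~6]{KK}. We have not seen that work and do not use it.

\subsection{The global problem}

Three examples show what a general answer has to account for.

\begin{example}\label{ex:1}
Let $P_{xy}=(xy-1)^2+y^2$. This Hessian has no real zeros, so with a smooth compactly supported cutoff the $L^2$ decay is $\lambda^{-1/2}$. Without a cutoff, we will find $\|T_{\lambda P}\|_{2\to2}\approx\min\{\lambda^{-1/4},\lambda^{-1/6}\}$.
\end{example}

\begin{example}\label{ex:2}
For $P=x^2y$, the operator $T_P$ is unbounded on $L^2$ \cite{KK}. It is bounded on $L^{3/2}$, by the Hardy--Littlewood--Paley inequality.
\end{example}

\begin{example}\label{ex:3}
Let $P=\lambda xy$ with $\lambda\ge1$, and $E=(0,1)^2$. Then $\|T_{P,E}\|_{\infty\to1}\approx\lambda^{-1/2}$, whereas a Knapp example on one box gives only $\lambda^{-1}$.
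\end{example}

We ask for a single geometric quantity that gives the norm for all $P,E,p,q$, uniformly over phases of a given degree.

\subsection{Main results}

Throughout the paper,
\[
a=\frac1q,\qquad b=\frac1{p'},\qquad \frac1s=\max\{0,\,a+b-1\}=\max\Big\{0,\,\frac1q-\frac1p\Big\}.
\]
A set has \emph{complexity at most $d$} if it is a Boolean combination of at most $d$ sets $\{F>0\}$, with $F$ a polynomial of degree at most $d$. A \emph{box} is a product $I\times J$ of bounded nonempty open intervals.

\begin{definition}
A box $Q$ is \emph{flat} if $|Q|\sup_Q|P_{xy}|\le1$. A family of planar sets is \emph{separated} if their $x$-projections are pairwise disjoint and their $y$-projections are pairwise disjoint. The \emph{Knapp constant} of $P$ on $E$ is
\[
\K_{p,q}(P,E)=\sup\big\|\big(|I_\nu|^a|J_\nu|^b\big)_\nu\big\|_{\ell^s},
\]
where the supremum runs over finite separated families of flat boxes $I_\nu\times J_\nu\subset E$.
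\end{definition}

If $p\le q$, then $s=\infty$ and single boxes suffice. In particular, $\K_{2,2}(P,E)^2$ is the supremum of the areas of the flat boxes in $E$.

\begin{main}
Let $d\ge1$ and $1\le p,q\le\infty$. There is a constant $C=C(d,p,q)$ such that
\[
\tfrac12\,\K_{p,q}(P,E)\le\|T_{P,E}\|_{p\to q}\le C\,\K_{p,q}(P,E)
\]
for every real polynomial $P$ of degree at most $d$ and every nonempty open set $E\subset\R^2$ of complexity at most $d$.
\end{main}

The dichotomy of Theorem~\ref{thm:KK} therefore holds in general.

\begin{corollary}\label{cor:dich}
Fix $P,E,p,q$.
\begin{enumerate}
\item[\rm(A)] If $\K_{p,q}(P,E)<\infty$, then $T_{\lambda P,E}\colon L^p\to L^q$ is bounded for all $\lambda>0$. If also $p\le q$, there are $\sigma_0,\sigma_\infty\ge0$ such that, with constants independent of $\lambda$,
\[
\|T_{\lambda P,E}\|_{p\to q}\approx
\begin{cases}\lambda^{-\sigma_\infty},&\lambda\ge1,\\ \lambda^{-\sigma_0},&0<\lambda<1.\end{cases}
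\]
These exponents are rational when $1/p$ and $1/q$ are rational.
\item[\rm(B)] If $\K_{p,q}(P,E)=\infty$, then $T_{\lambda P,E}\colon L^p\to L^q$ is unbounded for all $\lambda>0$.
\end{enumerate}
\end{corollary}

On the plane, the norm can be computed from the derivatives of the phase.

\begin{corollary}\label{cor:formula}
Let $1<p\le q<\infty$ and $\deg P\le d$. Let $\Theta$ be the polytope of nonnegative vectors $(\theta_\alpha)$, indexed by $\alpha\in\{1,\dots,d\}^2$, with $\sum_\alpha\theta_\alpha\alpha=(a,b)$. Then
\[
\|T_P\|_{p\to q}^{-1}\approx\inf_{z\in\R^2}\ \max_{\theta\in\Theta}\ \prod_\alpha|\partial^\alpha P(z)|^{\theta_\alpha},
\]
with constants depending only on $d,p,q$. Here $0^0=1$, $\infty^{-1}=0$ and $\max\emptyset=0$.
\end{corollary}

The maximum is attained at a vertex of $\Theta$, so only finitely many products occur, each with at most two factors.

\paragraph{The examples revisited.}
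In Example~\ref{ex:1}, every box satisfies $\sup_Q|xy-1|\gtrsim|Q|^{1/2}+|Q|$, so flat boxes for $\lambda P$ satisfy $\lambda(|Q|^2+|Q|^3)\lesssim1$. The boxes with center $(x,1/x)$ and sides $\varepsilon x,\varepsilon/x$ show, as $x\to\infty$, that this is sharp. In Example~\ref{ex:2}, flat boxes satisfy $|I|^2|J|\lesssim1$, which is sharp for boxes centered on the $y$-axis. So for $p\le q$ the operator is bounded exactly when $p'=2q$. In Example~\ref{ex:3}, about $\lambda^{1/2}$ squares of side $\lambda^{-1/2}$ along the diagonal realize the norm.

\subsection{An application to uniform van der Corput estimates}

\begin{corollary}\label{cor:vdc}
Let $\deg P\le d$, let $E$ be open of complexity at most $d$, and let $j,k\ge1$. If $|\partial_x^j\partial_y^kP|\ge1$ on $E$, then
\[
\|T_{\lambda P,E}\|_{p\to p}\le C_d\,\lambda^{-\frac1{j+k}}\qquad\text{for } p=\frac{j+k}{j}\text{ and all }\lambda>0.
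\]
\end{corollary}

Phong, Stein and Sturm \cite{PSS} proved this on the unit square with a logarithmic loss. They removed the loss on $L^2$ in the presence of a smooth cutoff. Xiao \cite{Xiao} obtained the sharp rate for a fixed real-analytic phase, with a constant depending on the phase, and asked for a uniform version. Shi \cite{Shi} proved one for weighted homogeneous polynomials. Corollary~\ref{cor:vdc} settles the case of all polynomials of bounded degree. By Fourier inversion, a smooth cutoff $\chi$ can be inserted at the cost of a factor $\|\widehat\chi\|_1$.

\subsection{Further related work}

\paragraph{Local estimates.}
The operator van der Corput lemma and the Whitney-type decompositions used below go back to Phong and Stein \cite{PS94,PS97}. Rychkov \cite{Ryc} and Greenblatt \cite{Gre} treated smooth phases on $L^2$. Section~\ref{sec:near} follows the established scheme of interpolating a damped $L^2$ estimate \cite{PS98} with an endpoint estimate in a Hardy or BMO space adapted to the phase \cite{PS86}; see \cite{SY,Xiao,Shi}.

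\paragraph{Uniform and weighted estimates.}
Uniform bounds under a lower bound on one derivative were studied by Carbery, Christ and Wright \cite{CCW}. The device of cutting an algebraic domain into regions between monotone graphs is taken from \cite{PSS}. For product phases $A(x)B(y)$, our problem is a weighted Fourier inequality of Pitt type; see \cite{BH}.

\subsection*{Idea of the proof and organization}

\paragraph{Idea of the proof.}
Puiseux expansions vary badly with the coefficients, so we avoid them. We cut $E$ into boundedly many separated families of boxes and curvilinear triangles, and tile each piece by products of Whitney intervals. Away from the curved side, the Hessian is comparable to the largest of finitely many monomials. We sum these tiles by real interpolation, or by factoring through $L^2$ with weights supplied by convex duality. Near the curved side, the size of the Hessian depends only on the distance to the curve, and one complex interpolation handles all scales.

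\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} contains the decomposition and the basic lemmas. The upper and lower bounds are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and the corollaries in Section~\ref{sec:cor}.

\paragraph{Notation.}
Implicit constants depend only on $d,p,q$ unless stated otherwise. We put $H=P_{xy}$ and $\K(E)=\K_{p,q}(P,E)$, and write $\|\cdot\|$ for the $L^p\to L^q$ norm. The operator with kernel $\ee^{\ii P}A$ is $T[A]$, and $T[E]=T[\mathbf 1_E]$. The concentric dilates of an interval or box are written $CI$ and $CR$. A function has \emph{constant sign} if it is positive throughout, negative throughout, or identically zero.

\section{Preliminaries}\label{sec:prelim}

\subsection{First reductions}

An affine change of $x$ and an affine change of $y$ multiply $\|T[E]\|$ and $\K(E)$ by the same factor. Both quantities are preserved if we exchange $x$ with $y$ and $a$ with $b$. For a separated family of open sets $E_\nu$,
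\begin{equation}\label{eq:sep}
\Big\|T\Big[\bigcup E_\nu\Big]\Big\|=\big\|(\|T[E_\nu]\|)_\nu\big\|_{\ell^s},\qquad
\big\|(\K(E_\nu))_\nu\big\|_{\ell^s}\le\K\Big(\bigcup E_\nu\Big).
\end{equation}
The first relation is H\"older's inequality for sequences and its converse. The second follows from the definition of $\K$.

We use the following facts about semialgebraic sets; see \cite{BPR,vdD}. A first-order formula of bounded length, applied to sets of bounded complexity, defines a set of bounded complexity. Such a subset of $\R$ is a union of $O(1)$ points and intervals. A function of one variable whose graph has bounded complexity is $C^1$ outside $O(1)$ points. Finally, any $O(1)$ planar sets of bounded complexity admit a compatible cylindrical decomposition into $O(1)$ cells of bounded complexity.

For the upper bound we may intersect $E$ with a large square, and so assume that it is bounded. If $b=0$, then $\|T[E]\|$ is the essential supremum of the $a$-th powers of the measures of the horizontal sections of $E$. Each section is a union of $O(1)$ intervals, and every compact subinterval of a section can be thickened to a flat box in $E$. This proves the upper bound for $b=0$, and by symmetry for $a=0$.

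If $a,b>0$ and $t=a+b<1$, the Knapp constant for $(a,b)$ is the $t$-th power of that for $(a/t,b/t)$. The upper bound for $(a,b)$ then follows from that for $(a/t,b/t)$, by Riesz--Thorin interpolation with $\|T[E]\|_{1\to\infty}\le1$. Until the end of Section~\ref{sec:upper} we therefore assume
\[
a,b>0,\qquad a+b\ge1,\qquad\text{and we put}\quad c=\min\{a,b,\tfrac12\}.
\]

\subsection{Decomposition into model regions}

Let $F$ be a polynomial of bounded degree, $Q$ a box with sides $u,v$, and $C\ge1$ a fixed constant. Since all norms on a finite-dimensional space are equivalent,
\begin{equation}\label{eq:poly}
\sup_{CQ}|F|\approx\sup_Q|F|\approx\max_\alpha|\partial^\alpha F(z)|\,u^{\alpha_1}v^{\alpha_2}\qquad\text{for all } z\in\overline{CQ}.
\end{equation}
The same holds in one variable.

Call a function $\varphi$ on a bounded open interval $X$ \emph{regular} if $|\varphi(x')|\approx|\varphi(x)|$ whenever $|x'-x|\le\frac12\dist(x,\partial X)$. Regularity passes to subintervals. By chaining, it implies that $|\varphi|$ is comparable to a constant on every interval $X'\subset X$ with $|X'|\lesssim\dist(X',\partial X)$.

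\begin{lemma}\label{lem:reg}
{\rm(1)} A polynomial of bounded degree whose absolute value is monotone on $X$ is regular on $X$.

{\rm(2)} If $\varphi\colon X\to\R$ has a graph of bounded complexity, then $O(1)$ points cut $X$ into intervals on which $\varphi$ is regular.
\end{lemma}

\begin{proof}
(1) Suppose that $|F|$ is nondecreasing on $X=(x_0,x_1)$. If $|x'-x|\le\dist(x,\partial X)$, then \eqref{eq:poly} gives $|F(x')|\lesssim\sup_{(x_0,x)}|F|=|F(x)|$. If $|x'-x|\le\frac12\dist(x,\partial X)$, this also applies with $x$ and $x'$ exchanged.

(2) The graph has no interior point, so it lies in the zero set of a nonzero polynomial $\sum_k c_k(x)w^k$ of bounded degree. Cut $X$ so that, on each piece, $\varphi$ and all $c_k,c_k'$ have constant sign and the order of the numbers $|c_k\varphi^k|$ is fixed. Consider a piece where $\varphi\ne0$. Since $\sum c_k\varphi^k=0$, the two largest terms are nonzero and comparable. Hence $|\varphi|^{k-l}\approx|c_l/c_k|$ for fixed $k\ne l$, and (1) applies to $c_k$ and $c_l$.
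\end{proof}

\begin{definition}
A \emph{model region} is a set $\Omega$ on which $H,H_x,H_y$ have constant sign, and which is either $(0,1)^2$ or a triangle
\[
\{(x,y)\in(0,1)^2:y<\phi(x)\}.
\]
Here $\phi$ is an increasing $C^1$ diffeomorphism of $(0,1)$ such that $\phi'$, $(\phi^{-1})'$ and all the functions $x\mapsto(\partial_y^kH)(x,\phi(x))$, $0\le k\le d$, are regular.
\end{definition}

\begin{proposition}\label{prop:model}
It suffices to prove $\|T[\Omega]\|\lesssim\K(\Omega)$ for model regions.
\end{proposition}

\begin{proof}
Up to a null set, $E$ is a disjoint union of $O(1)$ cells
\[
\{x\in X,\ \phi_1(x)<y<\phi_2(x)\}
\]
of bounded complexity, on which $H,H_x,H_y$ have constant sign. Cutting $X$ further and using Lemma~\ref{lem:reg}, we arrange that each $\phi_i$ is either constant or a $C^1$ diffeomorphism onto its image with the regularity properties just listed.

Suppose first that $\sup\phi_1\le\inf\phi_2$. The horizontal lines at these two heights cut the cell into at most one box and two triangles. Each becomes a model region after affine changes of $x$ and $y$.

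This condition can fail only if $\phi_1,\phi_2$ are both increasing or both decreasing. By reflection, assume that they increase. Starting from any $x_0\in X$, define points $x_n\in X$, for positive and negative $n$, by $\phi_1(x_{n+1})=\phi_2(x_n)$ for as long as this can be solved. They do not accumulate in $X$, because $\phi_1<\phi_2$. On each interval into which they cut $X$ we have $\sup\phi_1\le\inf\phi_2$. Alternate pieces of the cell form a separated family, so \eqref{eq:sep} completes the proof.
\end{proof}

\subsection{Whitney boxes}

Fix a model region $\Omega$. Its horizontal and vertical sections are intervals, and $|H|$ is monotone on each. Applying Lemma~\ref{lem:reg}(1) in each variable, we obtain
\begin{equation}\label{eq:const}
\sup_{\frac32Q}|H|\approx\inf_{\frac32Q}|H|\qquad\text{for every box $Q$ with }2Q\subset\Omega.
\end{equation}

The \emph{Whitney intervals} are $I_i=(2^i,2^{i+1})$ and $1-I_i$, for $i\le-2$. Each satisfies $3I\subset(0,1)$. A \emph{Whitney box} is a product $R=I\times J$ of two of them. It is an \emph{interior box} if $2R\subset\Omega$, and a \emph{boundary box} if it meets $\Omega$ but is not interior. Boundary boxes occur only when $\Omega$ is a triangle.

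\begin{lemma}\label{lem:bdry}
If $R=I\times J$ is a boundary box, then $2R$ meets the graph of $\phi$, and
\[
\phi'\approx|J|/|I|\ \text{ on }\tfrac52I,\qquad(\phi^{-1})'\approx|I|/|J|\ \text{ on }\tfrac52J.
\]
The doubles of the boundary boxes split into $O(1)$ separated families.
\end{lemma}

\begin{proof}
The box $2R$ is connected and contained in $(0,1)^2$, so it contains a point $(x_0,\phi(x_0))$. By regularity, $\phi'\approx\phi'(x_0)$ on $\frac52I$. Hence
\[
\phi'(x_0)|I|\lesssim\dist(\phi(x_0),\{0,1\})\lesssim|J|.
\]
The same argument for $\phi^{-1}$ gives the reverse inequality, and the first assertion follows. Thus each of $I$ and $J$ determines the length of the other up to a bounded factor. There are two Whitney intervals of each length, so each Whitney interval is a side of $O(1)$ boundary boxes. Also, the double of a Whitney interval meets $O(1)$ other doubles. This gives the last assertion.
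\end{proof}

\subsection{Analytic lemmas}

\begin{lemma}\label{lem:ibp}
Let $A\in C_c^\infty(\R)$ satisfy $|\supp A|\lesssim h$ and $|A^{(n)}|\lesssim h^{-n}$ for $n\le2$. Let $\Phi$ be real and smooth, with $|\Phi'|\gtrsim\rho$ and $|\Phi^{(n+1)}|\lesssim\rho h^{-n}$ on $\supp A$ for $n=1,2$. Then $|\int\ee^{\ii\Phi}A|\lesssim h(1+\rho h)^{-2}$.
\end{lemma}

\begin{proof}
Use the trivial bound if $\rho h\le1$. Otherwise integrate by parts twice.
\end{proof}

\begin{lemma}[Oscillatory estimate, cf.\ \cite{PS94}]\label{lem:osc}
If $|H|\approx\mu>0$ on $\frac32R$, where $R=I\times J$, then $\|T[R]\|_{2\to2}\lesssim\mu^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a bump function adapted to $\frac32R$ and equal to $1$ on $R$. Then $T[R]=\mathbf 1_IT[\chi]\mathbf 1_J$. By \eqref{eq:poly}, Lemma~\ref{lem:ibp} applies to the kernel of $T[\chi]^*T[\chi]$, with $\Phi(x)=P(x,y')-P(x,y)$, $h=|I|$ and $\rho=\mu|y-y'|$. Schur's test finishes the proof.
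\end{proof}

\begin{lemma}[Packing a box]\label{lem:pack}
If $|H|\lesssim\mu$ on $R=I\times J$, then
\[
\K(R)\gtrsim|I|^a|J|^b(1+\mu|R|)^{-c}.
\]
\end{lemma}

\begin{proof}
Choose an integer $n\approx1+\mu|R|$ such that every sub-box of area at most $|R|/n$ is flat. Shrinking $I$ or $J$ by the factor $n$ gives the estimate with the exponent $a$ or $b$ in place of $c$. Next let $m=\lceil\sqrt n\,\rceil$, and place $m$ boxes with sides $|I|/m,|J|/m$ along the diagonal of $R$. They give $|I|^a|J|^bm^{1/s-a-b}=|I|^a|J|^bm^{-1}$, which is the estimate with the exponent $\frac12$.
\end{proof}

In a subset of $\Z^2$, a \emph{row} consists of the pairs $(i,k)$ with fixed $i$, and a \emph{column} of those with fixed $k$. A \emph{matching} is a subset with at most one element in each row and each column.

\begin{lemma}\label{lem:match}
Let $\cE\subset\Z^2$ be finite and let $\alpha,\beta\ne0$. There is a matching $\cM\subset\cE$ with $\sum_{\cE}2^{\alpha i+\beta k}\lesssim_{\alpha,\beta}\sum_{\cM}2^{\alpha i+\beta k}$.
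\end{lemma}

\begin{proof}
Keep the largest term in each row, and then the largest remaining term in each column. At each step the discarded terms are controlled by a geometric series.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Let $\Omega$ be a model region. We treat the interior boxes first and the boundary boxes second.

\subsection{Away from the curve}\label{sec:away}

We consider each quarter of the unit square separately. After reflections, the Whitney boxes in a quarter are $R_{ik}=I_i\times I_k$. In this subsection we use only \eqref{eq:const}, the sign of $H$, and the fact that the sections of $\Omega$ are intervals. These properties survive reflections and the exchange of $x$ and $y$.

Write $H=\sum h_{mn}x^my^n$, and put
\[
\mu_{ik}=\max_{m,n}|h_{mn}|2^{im+kn},\qquad N_{ik}=2^{i+k}\mu_{ik},\qquad T_{ik}=T[R_{ik}].
\]
If $R_{ik}$ is interior, then \eqref{eq:const} and \eqref{eq:poly} with $z=0$ give $|H|\approx\mu_{ik}$ on $\frac32R_{ik}$. Let $\cE$ be a finite set of indices of interior boxes, and let $T_\cE=\sum_\cE T_{ik}$.

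\begin{lemma}\label{lem:orth}
If $|\beta_{ik}|\le\mu_{ik}^{1/2}$, then $\|\sum_\cE\beta_{ik}T_{ik}\|_{2\to2}\lesssim1$.
\end{lemma}

\begin{proof}
We may assume $H\not\equiv0$. Each summand has norm $O(1)$ by Lemma~\ref{lem:osc}, and $T_{ik}^*T_{i'k'}=0$ unless $i=i'$. Let $k'\le k-2$. The kernel of $T_{ik}^*T_{ik'}$ is $\int_{I_i}\ee^{\ii\Phi(x)}dx$, where $\Phi(x)=P(x,y')-P(x,y)$, $y\in I_k$ and $y'\in I_{k'}$. The segment $\{x\}\times[y',y]$ lies in $\Omega$, so $H$ has one sign on it. Therefore
\[
|\Phi'(x)|\ge\int_{y-2^{k-2}}^y|H(x,t)|\,dt\gtrsim2^k\mu_{ik}.
\]
The polynomial $\Phi'$ has $O(1)$ intervals of monotonicity, so van der Corput's lemma bounds the kernel by $O((2^k\mu_{ik})^{-1})$. Taking the Hilbert--Schmidt norm and using $\mu_{ik'}\le\mu_{ik}$, we get
\[
(\mu_{ik}\mu_{ik'})^{1/2}\|T_{ik}^*T_{ik'}\|_{2\to2}\lesssim2^{-(k-k')/2}.
\]
The products $T_{ik}T_{i'k'}^*$ are treated symmetrically, and the Cotlar--Stein lemma \cite[Chapter~VII]{St93} applies.
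\end{proof}

\begin{proposition}\label{prop:away}
We have $\|T_\cE\|\lesssim\K(\Omega)$.
\end{proposition}

Split $\cE$ into $O(1)$ parts. We may then assume that one monomial $(m,n)$ attains the maximum in $\mu_{ik}$ throughout $\cE$, and that either $N_{ik}\le1$ throughout or $N_{ik}>1$ throughout. In particular,
\begin{equation}\label{eq:N}
N_{ik}=|h_{mn}|\,2^{(m+1)i+(n+1)k}\qquad\text{on }\cE.
\end{equation}
The following three cases prove the proposition.

\subsubsection{Boxes without oscillation}

Assume $N_{ik}\le1$, and let $M_{ik}=2^{ia+kb}$. By Lemma~\ref{lem:pack}, $M_{ik}\lesssim\K(R_{ik})$. Boxes indexed by a matching are separated. So \eqref{eq:sep} and Lemma~\ref{lem:match} give $\|M\|_{\ell^s(\cE)}\lesssim\K(\Omega)$; for $s=\infty$ this is immediate.

Let $k^*(i)$ be the largest $k$ in row $i$, and $i^*(k)$ the largest $i$ in column $k$. With $\varepsilon=\frac14\min\{a,b\}$, put
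\[
e_{ik}=2^{\varepsilon(k-k^*(i))},\quad e'_{ik}=2^{\varepsilon(i-i^*(k))},\quad f_k=\|f\|_{L^p(I_k)},\quad g_i=\|g\|_{L^{q'}(I_i)}.
\]
Since $1/s+1/p+1/q'=1$, H\"older's inequality gives
\[
\Big|\int g\,T_\cE f\Big|\le\sum_\cE M_{ik}f_kg_i
\le\Big\|\frac{M}{ee'}\Big\|_{\ell^s(\cE)}\|e'_{ik}f_k\|_{\ell^p(\cE)}\|e_{ik}g_i\|_{\ell^{q'}(\cE)}.
\]
The last two factors are $O(\|f\|_p)$ and $O(\|g\|_{q'})$. For the first, use $(ee')^{-1}\le e^{-2}+(e')^{-2}$. In each row, $M_{ik}e_{ik}^{-2}$ decays geometrically from the value $M_{i,k^*(i)}$, and $M_{ik}(e'_{ik})^{-2}$ behaves in the same way in each column. So the first factor is $O(\|M\|_{\ell^s(\cE)})$, as required.

\subsubsection{Oscillating boxes with $\min\{a,b\}\le\frac12$}

Assume $N_{ik}>1$. By symmetry we may take $b\le\frac12$, so that $q\le p\le2$ and $p>1$. Let $\mu_i$ be the minimum of $\mu_{ik}$ in row $i$, attained at $k(i)$. Put
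\[
\ell_i=\frac1{2^i\mu_i}=\frac{2^{k(i)}}{N_{i,k(i)}},\qquad\rho_i=2^{ia}\ell_i^{\,b}.
\]
By \eqref{eq:N}, $\sum_iN_{ik}^{-1}\le2$ in each column. We can therefore choose pairwise disjoint intervals $J_i\subset I_{k(i)}$ of lengths $\ell_i/2$. The boxes $I_i\times J_i$ are separated, so Lemma~\ref{lem:pack} and \eqref{eq:sep} give
\[
\|\rho\|_{\ell^s}\lesssim\K(\Omega).
\]

It remains to prove $\|T_\cE\|\lesssim\|\rho\|_{\ell^s}$. Let $F_i=\mathbf 1_{I_i}T_\cE f$. H\"older's inequality and Lemma~\ref{lem:orth} give
\begin{equation}\label{eq:Fi}
\|F_i\|_q\le2^{i(a-1/2)}\|F_i\|_2,\qquad\sum_i\mu_i\|F_i\|_2^2\lesssim\|f\|_2^2.
\end{equation}
If $b=\frac12$, the first inequality reads $\|F_i\|_q\le\rho_i\mu_i^{1/2}\|F_i\|_2$. We conclude by H\"older's inequality with $1/q=1/s+1/2$.

If $b<\frac12$, let $\kappa(t)=\inf\{\|f_0\|_1+t\|f_1\|_2:f=f_0+f_1\}$. The real interpolation identity $(L^1,L^2)_{2b,p}=L^p$ \cite[Chapter~5]{BL} says that
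\[
\big\|\big(2^{-hb}\kappa(2^{h/2})\big)_{h\in\Z}\big\|_{\ell^p}\approx\|f\|_p.
\]
Apply the trivial bound $\|F_i\|_2\le2^{i/2}\|f\|_1$ to $f_0$, and \eqref{eq:Fi} to $f_1$. Since $\mu_i^{-1/2}=2^{i/2}\ell_i^{1/2}$, this gives $\|F_i\|_q\lesssim2^{ia}\kappa(\ell_i^{1/2})$. Group the rows according to the integer $h$ with $2^{h-1}<\ell_i\le2^h$, and let $i(h)$ be the largest row in the group. Summing a geometric series in each nonempty group, we obtain
\[
\|T_\cE f\|_q\lesssim\big\|\big(\rho_{i(h)}\,2^{-hb}\kappa(2^{h/2})\big)_h\big\|_{\ell^q}\lesssim\|\rho\|_{\ell^s}\|f\|_p.
\]

\subsubsection{Oscillating boxes with $a,b>\frac12$}

Assume $N_{ik}>1$, and note that now $c=\frac12$ and $s<\infty$. Put
\[
\theta=s(a-\tfrac12)\in(0,1),\qquad w_{ik}=\big(2^{ia+kb}N_{ik}^{-1/2}\big)^s,
\]
so that $1-\theta=s(b-\frac12)$. Let $\Gamma$ be the maximum of the concave function
\begin{equation}\label{eq:prog}
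\sum_\cE w_{ik}\,\xi_{ik}^{\theta}\eta_{ik}^{1-\theta}
\quad\text{subject to}\quad
\xi_{ik},\eta_{ik}\ge0,\quad\sum_k\xi_{ik}\le1,\quad\sum_i\eta_{ik}\le1.
\end{equation}
We show that $\|T_\cE\|\lesssim\Gamma^{1/s}\lesssim\K(\Omega)$.

For the second inequality, consider first the terms with $\xi_{ik}\eta_{ik}N_{ik}\ge1$. The constraints allow us to choose separated boxes $R'_{ik}\subset R_{ik}$ with sides $\xi_{ik}2^i$ and $\eta_{ik}2^k$. By Lemma~\ref{lem:pack},
\[
w_{ik}\xi_{ik}^\theta\eta_{ik}^{1-\theta}\lesssim\K(R'_{ik})^s,
\]
so these terms sum to $O(\K(\Omega)^s)$. Each remaining term is at most $w_{ik}N_{ik}^{-\varepsilon}$, for any $0<\varepsilon\le\min\{\theta,1-\theta\}$. By \eqref{eq:N}, this is a constant multiple of $2^{\alpha i+\beta k}$. We can choose $\varepsilon$, depending only on $a,b,m,n$, so that $\alpha,\beta\ne0$. Lemmas~\ref{lem:match} and~\ref{lem:pack} then give, for some matching $\cM$,
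\[
\sum_\cE w_{ik}N_{ik}^{-\varepsilon}\lesssim\sum_\cM w_{ik}\lesssim\sum_\cM\K(R_{ik})^s\le\K(\Omega)^s.
\]

For the first inequality, note that the constraints in \eqref{eq:prog} are strictly feasible. By Lagrange duality \cite[Theorem~28.2]{Roc}, there are $u_i,v_k\ge0$, indexed by the rows and columns of $\cE$, such that
\[
\Gamma=\sum_iu_i+\sum_kv_k+\sup_{\xi,\eta\ge0}\sum_\cE\big(w_{ik}\xi_{ik}^\theta\eta_{ik}^{1-\theta}-u_i\xi_{ik}-v_k\eta_{ik}\big).
\]
By homogeneity, the supremum is zero and each summand is always nonpositive. This forces $u_i,v_k>0$. Taking $\xi_{ik}=1/u_i$ and $\eta_{ik}=1/v_k$ gives $w_{ik}\le2u_i^\theta v_k^{1-\theta}$, and hence
\[
\mu_{ik}^{-1/2}\le2U_iV_k,\qquad\text{where }U_i=(2^{-i}u_i)^{a-1/2},\quad V_k=(2^{-k}v_k)^{b-1/2}.
\]
Let $U=\sum U_i\mathbf 1_{I_i}$ and $V=\sum V_k\mathbf 1_{I_k}$. Then $T_\cE f=U\cdot S(Vf)$, where $S=\sum_\cE(U_iV_k)^{-1}T_{ik}$ has norm $O(1)$ on $L^2$ by Lemma~\ref{lem:orth}. By H\"older's inequality,
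\[
\|T_\cE\|\lesssim\|U\|_{1/(a-1/2)}\|V\|_{1/(b-1/2)}
=\Big(\sum u_i\Big)^{a-1/2}\Big(\sum v_k\Big)^{b-1/2}\le\Gamma^{1/s}.
\]
This completes the proof of Proposition~\ref{prop:away}.

\subsection{Near the curve}\label{sec:near}

\begin{proposition}\label{prop:near}
Every boundary box $R$ satisfies $\|T[\Omega\cap R]\|\lesssim\K(\Omega\cap2R)$.
\end{proposition}

\subsubsection{Geometry and dyadic decomposition}

Rescale so that $R=I\times J$ is a unit square. By Lemma~\ref{lem:bdry}, $\phi'\approx1$ on $\frac52I$, $(\phi^{-1})'\approx1$ on $\frac52J$, and $2R$ contains a point $(x_0,\phi(x_0))$.

For $z=(x,y)\in\Omega\cap2R$, put $t=\phi(x)-y$, so that $0<t\lesssim1$. Let $S(z)$ be the square with center $z$ and side $\varepsilon t$, for a small constant $\varepsilon>0$. Then $2S(z)\subset\Omega\cap\frac52R$. This observation and its symmetric counterpart give
\begin{equation}\label{eq:dist}
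\dist(z,\partial\Omega)\approx\phi(x)-y\approx x-\phi^{-1}(y).
\end{equation}
Define $\omega(t)=\sum_k|(\partial_y^kH)(x_0,\phi(x_0))|\,t^k$. We use \eqref{eq:const}, then \eqref{eq:poly} in the variable $y$, and then the regularity of $(\partial_y^kH)(x,\phi(x))$. The result is
\begin{equation}\label{eq:omega}
|H|\approx|H(z)|\approx\sum_k|(\partial_y^kH)(x,\phi(x))|\,t^k\approx\omega(t)\qquad\text{on }S(z).
\end{equation}

Let $\Delta$ be Stein's regularized distance \cite[Chapter~VI]{St70}. It is smooth on $\Omega$, and satisfies $\Delta\approx\dist(\cdot,\partial\Omega)$ and $|\partial^\alpha\Delta|\lesssim\Delta^{1-|\alpha|}$ with constants independent of $\Omega$. Choose $\chi\in C_c^\infty(\frac32R)$ equal to $1$ on $R$. Choose $\psi\in C_c^\infty(0,\infty)$ with $\sum_j\psi(2^{-j}t)=1$ for $t>0$. Put
\[
A_j=\mathbf 1_\Omega\,\chi\,\psi(2^{-j}\Delta),\qquad T_j=T[A_j],\qquad\mu_j=\omega(2^j),\qquad N_j=4^j\mu_j.
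\]
The sequence $\mu_j$ is nondecreasing. Let $\cJ=\{j:A_j\not\equiv0\}$. For $j\in\cJ$ we have $2^j\lesssim1$, and the horizontal and vertical sections of $\supp A_j$ have measure $O(2^j)$. Also $|\partial^\alpha A_j|\lesssim2^{-j|\alpha|}$. By \eqref{eq:omega} and \eqref{eq:poly},
\begin{equation}\label{eq:der}
|\partial^\alpha H|\lesssim\mu_j2^{-j|\alpha|}\qquad\text{within distance $O(2^j)$ of }\supp A_j.
\end{equation}

We claim that
\begin{equation}\label{eq:B}
B:=\sup_{j\in\cJ}2^j(1+N_j)^{-c}\lesssim\K(\Omega\cap2R).
\end{equation}
Take a point of $\supp A_j$, and let $t_1\approx2^j$ be its value of $t$. The curve $y=\phi(x)-t_1$ through this point has an arc of length $\gtrsim1$ in $\frac74R$. Since $\phi'\approx1$, we can center $\gtrsim2^{-j}$ separated squares $S(z)\subset\Omega\cap2R$ on this arc. By \eqref{eq:omega}, Lemma~\ref{lem:pack} and \eqref{eq:sep},
\[
\K(\Omega\cap2R)\gtrsim2^{-j/s}\,2^{j(a+b)}(1+N_j)^{-c}=2^j(1+N_j)^{-c},
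\]
which proves \eqref{eq:B}.

Let $r$ be the point of $[q,p]$ closest to $2$, so that $\min\{1/r,1/r'\}=c$. We have $T[\Omega\cap R]=\mathbf 1_I(\sum_jT_j)\mathbf 1_J$ and $|I|=|J|=1$. By H\"older's inequality, it suffices to prove
\begin{equation}\label{eq:goal}
\Big\|\sum_jT_j\Big\|_{r\to r}\lesssim B.
\end{equation}
The estimates above are symmetric in $x$ and $y$. So we may pass to the transpose and assume $r=1/c\ge2$.

Schur's test gives $\|T_j\|_{r\to r}\lesssim2^j$, so the indices with $N_j<1$ contribute $O(B)$. The remaining indices form a finite set $\cJ_1=\{j\in\cJ:N_j\ge1\}$.

\subsubsection{Cotlar--Stein summation}

Let $l\le j$ belong to $\cJ_1$. The kernel of $T_j^*T_l$ is
\[
\int\ee^{\ii\Phi(x)}\overline{A_j(x,y)}A_l(x,y')\,dx,\qquad\Phi(x)=P(x,y')-P(x,y).
\]
On the support of the integrand, $|y-y'|\lesssim2^j$. The vertical segment from $(x,y)$ to $(x,y')$ lies in $\Omega$, and a fixed fraction of it lies in $S(x,y)$. Hence \eqref{eq:omega} and \eqref{eq:der} give
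\[
|\Phi'|\gtrsim\mu_j|y-y'|,\qquad|\Phi^{(n+1)}|\lesssim\mu_j|y-y'|\,2^{-ln}.
\]
By Lemma~\ref{lem:ibp}, the kernel is $O\big(2^l(1+2^l\mu_j|y-y'|)^{-2}\big)$. For $l=j$, Schur's test yields
\begin{equation}\label{eq:Tj}
\|T_j\|_{2\to2}\lesssim\mu_j^{-1/2}.
\end{equation}
If $j-l$ exceeds a large constant, then $|y-y'|\approx2^j$ on the support, and Schur's test yields $\|T_j^*T_l\|_{2\to2}\lesssim2^{-j-l}\mu_j^{-2}$. Since $\mu_l\le\mu_j$ and $N_j\ge4^{j-l}N_l\ge4^{j-l}$,
\[
(\mu_j\mu_l)^{1/2}\|T_j^*T_l\|_{2\to2}\lesssim(N_jN_l)^{-1/2}\le2^{-(j-l)}.
\]
The same bound holds for $T_jT_l^*$, by symmetry. The Cotlar--Stein lemma gives
\begin{equation}\label{eq:L2}
\Big\|\sum_{j\in\cJ_1}\beta_j\mu_j^{1/2}T_j\Big\|_{2\to2}\lesssim\max_j|\beta_j|.
\end{equation}

\subsubsection{The endpoint estimate and interpolation}

Let $L$ range over the dyadic intervals of $\R$. If $L$ meets $2I$, choose $x_L\in L\cap2I$ and put $\vartheta_L(x)=P(x,\phi(x_L))$. Otherwise put $\vartheta_L=0$. Writing $G_L$ for the mean of $G$ on $L$, define
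\[
o_L(F)=\frac1{|L|}\int_L\big|\ee^{-\ii\vartheta_L}F-(\ee^{-\ii\vartheta_L}F)_L\big|,\qquad
F^\natural(x)=\sup_{L\ni x}o_L(F).
\]
We claim that
\begin{equation}\label{eq:BMO}
\sum_{j\in\cJ_1}2^{-j}o_L(T_jf)\lesssim\|f\|_\infty\qquad\text{for every }L.
\end{equation}
We may assume that $\|f\|_\infty=1$ and that $L$ meets $2I$. Put $\gamma_j=|L|2^j\mu_j$. This sequence at least doubles at each step, as does $N_j$.

The values of $T_jf$ on $L$ depend only on the values of $f$ on a set of measure $O(|L|+2^j)$. So \eqref{eq:Tj} and the Cauchy--Schwarz inequality give
\[
2^{-j}o_L(T_jf)\lesssim2^{-j}\mu_j^{-1/2}\big(1+2^j/|L|\big)^{1/2}\le N_j^{-1/2}+\gamma_j^{-1/2}.
\]
The terms with $\gamma_j\ge1$ therefore sum to $O(1)$.

If $\gamma_j<1$, then $|L|<2^j/N_j\le2^j$. Hence $|y-\phi(x_L)|\lesssim2^j$ whenever $x\in L$ and $(x,y)\in\supp A_j$. By \eqref{eq:der},
\[
\big|\partial_x\big(\ee^{\ii(P(x,y)-\vartheta_L(x))}A_j(x,y)\big)\big|\lesssim2^j\mu_j+2^{-j}\lesssim2^j\mu_j\qquad\text{for }x\in L.
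\]
Integrating over a vertical section of $\supp A_j$, we get $2^{-j}o_L(T_jf)\lesssim\gamma_j$. These terms also sum to $O(1)$, which proves \eqref{eq:BMO}.

Now consider the analytic family
\[
W_\zeta=\sum_{j\in\cJ_1}\beta_j\,2^{-j}N_j^{\zeta/2}\,T_j,\qquad\beta_j=2^jN_j^{-c}\lesssim B.
\]
It satisfies $W_{2c}=\sum_{\cJ_1}T_j$. On $\operatorname{Re}\zeta=0$, \eqref{eq:BMO} gives $\|(W_\zeta f)^\natural\|_\infty\lesssim B\|f\|_\infty$. On $\operatorname{Re}\zeta=1$, \eqref{eq:L2} gives $\|(W_\zeta f)^\natural\|_2\lesssim B\|f\|_2$, because $F^\natural$ is at most twice the maximal function of $F$.

The function $F^\natural$ is the supremum of the moduli of the linear expressions
\[
\frac1{|L(x)|}\int_{L(x)}\big(\ee^{-\ii\vartheta_{L(x)}}F-(\ee^{-\ii\vartheta_{L(x)}}F)_{L(x)}\big)(u)\,\eta(x,u)\,du,
\]
over measurable choices of $L(x)\ni x$ and $|\eta|\le1$. Applying Stein's interpolation theorem to each choice, as in \cite[Chapter~IV, \S5]{St93}, we obtain $\|(W_{2c}f)^\natural\|_r\lesssim B\|f\|_r$.

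Finally, $\big||F|-|w|\big|\le|\ee^{-\ii\vartheta_L}F-w|$ for every $w\in\mathbb C$. So the usual dyadic sharp function of $|F|$ is at most $2F^\natural$. The Fefferman--Stein inequality \cite[Chapter~IV]{St93} therefore gives $\|F\|_r\lesssim\|F^\natural\|_r$ for $F\in L^2$ and $2\le r<\infty$. This proves \eqref{eq:goal}, and with it Proposition~\ref{prop:near}.

\subsection{Completion of the upper bound}

By Proposition~\ref{prop:away} and dominated convergence, the union of all interior boxes contributes $O(\K(\Omega))$ to $\|T[\Omega]\|$. By Proposition~\ref{prop:near}, Lemma~\ref{lem:bdry} and \eqref{eq:sep}, so do the boundary boxes. Proposition~\ref{prop:model} now gives the upper bound in the Main Theorem.

\section{Lower bounds}\label{sec:lower}

Here $p$ and $q$ are arbitrary. For one box we use the usual Knapp test, as in \cite[Lemma~4.1]{KK}. If $Q=I\times J$ is flat with center $(x_0,y_0)$, then on $Q$
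\[
|P(x,y)-P(x_0,y)-P(x,y_0)+P(x_0,y_0)|=\Big|\int_{x_0}^x\!\int_{y_0}^yH\Big|\le\frac14.
\]
Testing on $f=\ee^{-\ii P(x_0,y)}\mathbf 1_J$ and $g=\ee^{-\ii P(x,y_0)}\mathbf 1_I$ gives $\|T[Q]\|\ge\frac12|I|^a|J|^b$.

Let $Q_\nu=I_\nu\times J_\nu\subset E$ be a finite separated family of flat boxes. Averaging over independent signs $\epsilon_\nu=\pm1$, we have
\[
\sum_\nu T[Q_\nu]=\mathbb E\Big[\Big(\sum_\nu\epsilon_\nu\mathbf 1_{I_\nu}\Big)T[E]\Big(\sum_\nu\epsilon_\nu\mathbf 1_{J_\nu}\Big)\Big].
\]
The left side thus has norm at most $\|T[E]\|$. By \eqref{eq:sep}, its norm is at least $\frac12\|(|I_\nu|^a|J_\nu|^b)_\nu\|_{\ell^s}$. This completes the proof of the Main Theorem.

\section{Boundedness and decay rates}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
Put $k(\lambda)=\K_{p,q}(\lambda P,E)$. This function is positive and nonincreasing. Shrinking horizontal sides gives $k(t\lambda)\ge t^{-a}k(\lambda)$ for $t\ge1$. So $k$ is either finite everywhere or infinite everywhere, and the Main Theorem gives the dichotomy.

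Suppose that $k$ is finite and $p\le q$. Then $k(\lambda)$ is a supremum over single boxes. It is therefore definable in the real field expanded by the functions $t\mapsto t^a$ and $t\mapsto t^b$. By Miller's theorem \cite{Mil}, every positive function definable in this structure is asymptotic at infinity to $Ct^\sigma$, with $C>0$ and $\sigma\in\mathbb Q(a,b)$. Apply this to $k(t)$ and $k(1/t)$. On compact subsets of $(0,\infty)$, monotonicity bounds $k$ above and below.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formula}]
For a box $Q$ with center $z$ and sides $u,v$, \eqref{eq:poly} gives
\begin{equation}\label{eq:jet}
|Q|\sup_Q|H|\approx\max_{\alpha_1,\alpha_2\ge1}|\partial^\alpha P(z)|\,u^{\alpha_1}v^{\alpha_2}.
\end{equation}
Hence $\K(\R^2)$ is comparable to the supremum of $u^av^b$ over all $z,u,v$ for which the right side is at most $1$. For fixed $z$, this is a feasible linear program in $(\log u,\log v)$. By linear programming duality, the optimal value of $u^av^b$ is the minimum of $\prod_\alpha|\partial^\alpha P(z)|^{-\theta_\alpha}$ over those $\theta\in\Theta$ that are supported where $\partial^\alpha P(z)\ne0$. It is infinite if there is no such $\theta$. Take reciprocals and apply the Main Theorem.
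\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vdc}]
By \eqref{eq:jet}, a box $I\times J\subset E$ that is flat for $\lambda P$ satisfies $\lambda|I|^j|J|^k\lesssim1$. Since $(a,b)=(j,k)/(j+k)$, we get $\K_{p,p}(\lambda P,E)\lesssim\lambda^{-1/(j+k)}$. Only finitely many $p$ occur for a given $d$.
\end{proof}

\section{Concluding remarks}

The Main Theorem shows that the norm depends, up to constants, only on the size of the Hessian. If $|P_{xy}|\le|\widetilde P_{xy}|$ on $E$ and both phases have degree at most $d$, then $\|T_{\widetilde P,E}\|_{p\to q}\lesssim\|T_{P,E}\|_{p\to q}$.

Corollary~\ref{cor:dich} also extends the Sobolev estimate of \cite{KK} for the Radon transform $\mathcal Rg(t,x)=\int g(t+P(x,y),y)\,dy$. By the Plancherel argument in \cite[Appendix~B]{KK}, for any polynomial $P$ the operator $|D_t|^\tau\mathcal R$ is bounded on $L^2(\R^2)$ if and only if $\K_{2,2}(P,\R^2)<\infty$ and $\sigma_0\le\tau\le\sigma_\infty$.

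Our constants depend on the degree, through \eqref{eq:poly} and the cell decomposition. The proof therefore does not answer Xiao's question \cite{Xiao} whether Corollary~\ref{cor:vdc} holds for all smooth phases with a constant depending only on $j$, $k$ and the cutoff.

\end{document}
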